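\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\px}{\partial_x}
\newcommand{\pt}{\partial_t}
\newcommand{\les}{\lesssim}
\newcommand{\lea}{\lessapprox}
\newcommand{\jb}[1]{\langle#1\rangle}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Focusing modified Benjamin-Ono equation]{Non-uniqueness and
ill-posedness for the focusing modified Benjamin-Ono equation below the
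energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the equation $\pt u+\mathcal H\px^2u=u^2u_x$ on the line and every
$0\le s<1/2$, we construct a dense set of data in $H^s$ each of which has
a continuum of solutions in $C([0,T];H^s)$. These solutions separate
immediately, and all of them are strong limits of smooth solutions. Hence
the solution map has no continuous extension to any open subset of $H^s$.
The Kenig--Takaoka threshold $s=1/2$ is therefore optimal even for mere
continuity, and Guo's conjecture of well-posedness for $s>1/4$ is false in
the focusing case. We also show that below $H^{1/2}$ the deep-water limit
of the focusing modified finite-depth-fluid equation is not unique.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about real-valued solutions of the focusing modified
Benjamin-Ono (mBO) equation
\begin{equation}\label{mBO}
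\pt u+\mathcal H\px^2u=u^2u_x,\qquad u(0,x)=u_0(x),\qquad x\in\R,
\end{equation}
where the Hilbert transform $\mathcal H$ has symbol $-i\sgn\xi$. It is the
limit as $\delta\to\infty$ of the focusing modified finite-depth-fluid
equation
\begin{equation}\label{mFDF}
\pt u+\mathcal G_\delta\px^2u=u^2u_x,
\end{equation}
where $\mathcal G_\delta$ has symbol
$-i[\coth(2\pi\delta\xi)-(2\pi\delta\xi)^{-1}]$. The reflection
$x\mapsto-x$ gives the form used by Guo and Wang \cite{GW}. The scaling
$u\mapsto\mu^{-1/2}u(t/\mu^2,x/\mu)$ preserves \eqref{mBO}, so the
critical space is $L^2$. Smooth solutions conserve the mass and the energy
\[
\int u^2\,dx,\qquad \int\frac12u\mathcal Hu_x-\frac1{12}u^4\,dx .
\]

Local well-posedness of \eqref{mBO} in $H^s$ was proved by Kenig and Koenig
\cite{KK} for $s\ge1$, by Molinet and Ribaud \cite{MR} for $s>1/2$, and by
Kenig and Takaoka \cite{KT} for $s=1/2$. For $s\ge1/2$ and small mass, Guo
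and Wang \cite{GW} obtained well-posedness at finite depth, uniformly for
$\delta\gtrsim1$, together with the deep-water limit. Below $H^{1/2}$ the
solution map is known not to be smooth or uniformly continuous
\cite{KT,GW}. This excludes iteration, but it does not exclude
well-posedness. The derivative Schr\"odinger equation has the same scaling
and the same obstruction, and it is well-posed in $L^2$ \cite{HKNV}. Guo
\cite{Guo} proved a priori bounds for \eqref{mBO} in $H^s$, $s>1/4$, and
conjectured that the solution map extends continuously to these spaces.
The recent paper of Byars \cite{By} lists the whole range $0\le s<1/2$ as
open. We settle this range.

\begin{theorem}\label{main}
Let $0\le s<1/2$. For every $u_0$ in a dense subset of $H^s(\R)$ there are
$T>0$ and functions $u^\beta\in C([0,T];H^s)\cap L^4_tL^\infty_x$,
$\beta\in\R/2\pi\Z$, with the following properties.

(a) Existence. Each $u^\beta$ solves \eqref{mBO} in distributions, has
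initial value $u_0$, and conserves mass.

(b) Approximation. Each $u^\beta$ is the limit in $C([0,T];H^s)$ of a
sequence of $H^\infty$ solutions of the equation.

(c) Non-uniqueness. There are times $T_k\downarrow0$ such that, whenever
$\beta\ne\beta'$, we have $u^\beta(T_k)\ne u^{\beta'}(T_k)$ for all large
$k$.
\end{theorem}

\begin{corollary}\label{cor}
Let $0\le s<1/2$ and $T>0$. There is no continuous map from a nonempty open
subset of $H^s$ to $\mathcal D'((0,T)\times\R)$ which agrees with the
classical solution for $H^\infty$ data. In view of \cite{KT}, for $s\ge0$
the problem \eqref{mBO} is locally well-posed in $H^s$ if and only if
$s\ge1/2$.
\end{corollary}

\begin{remark}
The data can be arbitrarily small, and every smooth function is a limit of
such data. The solutions are selected by smooth approximation of the data
alone, with no forcing term, unlike the weak solutions in \cite{Ch}. The
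proof uses the focusing sign and gives no information about the defocusing
equation.
\end{remark}

Our second result concerns the limit $\delta\to\infty$.

\begin{theorem}\label{limit}
Let $u_0$ and $u^\beta$ be as in Theorem \ref{main}. For every $\beta$
there are depths $\delta_n\to\infty$ and $H^\infty$ solutions $u_n$ of
\eqref{mFDF} with $\delta=\delta_n$ such that $u_n\to u^\beta$ in
$C([0,T];H^s)$. In particular $u_n(0)\to u_0$ for every $\beta$.
\end{theorem}

The solutions are built on a rapidly increasing sequence of frequencies
$N_k$. At frequency $N_k$ we place five wave packets. One of them is
modulationally unstable and amplifies a very small sideband of phase
$\beta$. The packets then collide. A five-wave resonance, whose coefficient
does not vanish for \eqref{mBO}, creates a very small sideband of the same
phase at frequency $N_{k-1}$, and the process repeats. The durations are
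summable. Thus $\beta$ descends from infinite frequency in finite time,
although it is absent from the limiting datum.

After their collision we lose pointwise control of the packets. They move
far ahead of the lower frequencies, but they still act on them through the
algebraic tail of $\mathcal H$. We must show that this action is smaller
than the new sideband, and that it grows no faster. The sideband has size
about $N_k^{-9/2}$, and we bound the action of the tail by $N_k^{-4.7}$.
The growth is controlled by an $\dot H^{1/2}$ estimate for the adjoint
equation, whose constant is exactly the rate of modulational instability.

Several ideas are borrowed. The instability is that of Benjamin and Feir
\cite{BF}. The passage of errors from small to large scales in finite time
goes back to Lorenz \cite{Lo}. In fluid equations, non-uniqueness has been
derived from instability \cite{ABC} and from lacunary inverse cascades
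\cite{CP}. Our approximate solutions combine nonlinear geometric optics
\cite{JMR} with Grenier's high-order expansions near an unstable state
\cite{Gr}. The one-sided weighted estimate is of the type used by Kato
\cite{Ka} and by Kenig and Martel \cite{KM}.

Section 2 fixes notation and the resonant frequencies, and Section 3
collects general estimates. We construct the approximate solution at one
frequency in Section 4, compute its collision in Section 5, and prove its
stability in Section 6. Theorems \ref{main} and \ref{limit} are proved in
Sections 7 and 8.

\section{Notation and Definitions}

Let $D=-i\px$ and $\omega(\xi)=\xi|\xi|$, so that
$\mathcal H\px^2=\px|D|=i\omega(D)$. Put
\[
\cP(v)=\pt v+\px|D|v-\tfrac13\px(v^3).
\]
Fix an even $\eta\in C_c^\infty(-2,2)$ with $0\le\eta\le1$ and $\eta=1$ on
$[-1,1]$. Let $P_{\le K}=\eta(D/K)$, and let $P_K$, $K=1,2,4,\dots$, be the
associated inhomogeneous dyadic projections. We write $\norm\cdot_p$ for
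the $L^p_x$ norm.

In Sections 2--6 we fix $s\in[0.49,1/2)$, $R\ge1$, and a number $\eps>0$
which is small in terms of $s$. For large $N$ put
\begin{equation}\label{param}
\begin{gathered}
a=N^\eps,\quad\lambda=N^{\eps^2},\quad N_-=N^{\eps^3},\quad
N_+=N^{\eps^{-3}},\quad h=N^{-1/2},\\
\tau=\tfrac92a^{-2}\log N_+,\qquad\tau'=N^{-1/20},\qquad I=[-\tau,\tau'].
\end{gathered}
\end{equation}
An exponent written $C$ is an absolute constant, independent of $\eps$.
Thus $N_-^C\ll\lambda$, $\lambda^C\ll a$ and $a^C\ll N^{1/100}$. The
constants implicit in $\les$ may depend on $s,R,\eps$ and the number of
derivatives taken, but not on $N$ or $\beta$. We write $X\lea Y$ for
$X\les a^CY$. We always take $N$ large in terms of $s,R,\eps$.

\begin{lemma}\label{freq}
Let $\mathbf s=(1,1,1,-1,-1)$. There is $\nu\in\R^5$, within distance
$1/10$ of $(4,1,1,3,3)$, such that
$\sum\mathbf s_j\nu_j=\sum\mathbf s_j\nu_j^2=0$ and, for $m\in\Z^5$:

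(a) $m\cdot\nu=0$ only if $m\in\Z\mathbf s$;

(b) $\omega(m\cdot\nu)=\sum m_j\nu_j^2$ only if
$m\in\Z\mathbf s+\{0,\pm e_1,\dots,\pm e_5\}$.
\end{lemma}

\begin{proof}
The form $Q=\sum\mathbf s_j\nu_j^2$ is nondegenerate on the hyperplane
$H=\{\mathbf s\cdot\nu=0\}$, because $(1,1,1,1,1)\notin H$. Its zero cone
in $H$ is irreducible and is smooth at $(4,1,1,3,3)$. Choose a nearby point
of the cone outside the zero set of each of the countably many forms
$m\cdot\nu$ and $(m\cdot\nu)^2\pm\sum m_j\nu_j^2$ which does not vanish on
the whole cone. Then (a) holds.

Under the hypothesis of (b), on $H$ we have an identity
$(m\cdot\nu)^2=\pm\sum m_j\nu_j^2+cQ=\sum d_j\nu_j^2$. Any four of the
$\nu_j$ are coordinates on $H$. So a diagonal form with $k$ nonzero
coefficients has rank $k$ on $H$ if $k\le4$, and rank at least $3$ if
$k=5$. Hence at most one $d_j$ is nonzero, and $m\in ne_j+\Z\mathbf s$ for
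some $j$ and some integer $n$. The hypothesis now reads $n|n|=n$.
\end{proof}

The $\nu_j$ are distinct by (a). Let $\xi_1=N\nu_1-a$ and $\xi_j=N\nu_j$
for $2\le j\le5$. Define the phases and tubes
\[
\theta_0=a(x-2\xi_1t)+\beta,\qquad\theta_j=\xi_jx-\xi_j^2t,\qquad
\cT_j=\{|x-2\xi_jt|\le400\lambda\},
\]
for $1\le j\le5$, and put $\cT_0=\cT_1$, $\cT=\bigcup\cT_j$. Two different
tubes meet only in the \emph{collision region} $|t|\les\lambda/N$,
$|x|\les\lambda$. For $p=(p_0,\dots,p_5)\in\Z^6$ write
\[
\Theta_p=\sum_{j=0}^5p_j\theta_j=\xi_px-\omega_pt+p_0\beta,\qquad
\Omega_p=\omega(\xi_p)-\omega_p,\qquad|p|=\sum_{j=1}^5|p_j|.
\]
The five colliding waves have indices
\[
\pi_1=e_1+e_0,\quad\pi_2=e_2,\quad\pi_3=e_3,\quad\pi_4=-e_4,\quad\pi_5=-e_5.
\]
Their sum $\psi$ satisfies $\Theta_\psi=a^2t+\beta$. We call an index
\begin{itemize}
\item \emph{primary} if it is $\pm e_j$ with $2\le j\le5$, or
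$\pm e_1+le_0$ with $l\in\Z$;
\item \emph{exceptional} if it is $k\psi+p'$, where $k\ne0$ and $p'$ is
zero or primary;
\item \emph{secondary} otherwise. In particular $0$ is secondary.
\end{itemize}
Exceptional indices have $|p|\ge4$. Those with $|p|\le5$ are $\pm\psi$,
$\pm(\psi-\pi_j)$ and $\pm(\psi-\pi_1)+le_0$.

Only a finite set of indices, independent of $N$, will occur. With
$m=(p_1,\dots,p_5)$ we have $\xi_p=Nm\cdot\nu+a(p_0-p_1)$. Thus $\xi_p=0$
on $\Z\psi$, and $|\xi_p|\ge a$ elsewhere. If the equality in Lemma
\ref{freq}(b) fails, then $|\Omega_p|\gtrsim N^2$. If it holds, then
\[
\Omega_p=2aN(|m\cdot\nu|-\nu_1)(p_0-p_1)+O(a^2).
\]
Consequently
\begin{equation}\label{gap}
|\Omega_p|\gtrsim aN\qquad\text{for every secondary }p\ne0.
\end{equation}

Finally, $A=\cO(\mu)$ means that for all $i,j\ge0$ and $t\in I$,
\[
\norm{\jb{x/N}\px^i\pt^jA(t)}_2\les\lambda^i(N\lambda)^j(\log N)^k\mu(t),
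\]
where $k$ may depend on $i,j,\eps$ but not on $N$. Sobolev's inequality
gives the same bounds in $L^\infty$ with an extra factor $\lambda^{1/2}$.
In particular $\cO(\mu)\cO(\mu')=\cO(\lambda^{1/2}\mu\mu')$.

\section{A Priori and Linear Estimates}

We use two published results. By \cite{KT}, a datum in $H^\infty$ has a
unique local $H^\infty$ solution of \eqref{mBO}, which continues as long as
its $H^{1/2}$ norm is bounded. By \cite{Guo} (Theorem 1.3 of the arXiv
version), for $s>1/4$ and $R>0$ there are $T,C_R>0$ such that every
solution $u\in C([0,T];H^\infty)$ with $\norm{u(0)}_{H^s}\le R$ satisfies
$\norm{u(t)}_{H^s}\le C_R\norm{u(0)}_{H^s}$ on $[0,T]$.

\begin{lemma}\label{apriori}
There is $T=T(s,R)\in(0,1]$ such that every $H^\infty$ datum of $H^s$ norm
at most $R$ has a smooth solution on $[0,T]$, and
\begin{equation}\label{ap}
\norm u_{L^\infty_tH^s}+\sup_KK^{1/5}\norm{P_Ku}_{L^4_tL^\infty_x}\les1.
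\end{equation}
\end{lemma}

\begin{proof}
Suppose the lifespan $T^*$ does not exceed Guo's time $T$. Scaling with
$\mu\ge1$ does not increase the $H^s$ norm. Stretching $[0,T']$ to $[0,T]$
for $T^*/2\le T'<T^*$, we see that $u$ is bounded in $H^s\subset L^4$ on
$[0,T^*)$. Energy conservation then bounds the $H^{1/2}$ norm, a
contradiction.

For the second bound we follow Koch and Tzvetkov \cite{KoT}. On an interval
of length $1/K$, the Strichartz estimate and
$\norm{u^3}_{H^{3s-1}}\les\norm u_{H^s}^3$ give
$\norm{P_Ku}_{L^4L^\infty}\les K^{1-3s}$. Summing over these intervals
gives $K^{5/4-3s}\le K^{-1/5}$.
\end{proof}

The exact constant in the next lemma is essential.

\begin{lemma}\label{hankel}
Let $c,\varphi\in H^\infty$ be real. If the Fourier transform of a complex
function $\tilde c\in H^\infty$ agrees with that of $c$ on $(0,\infty)$,
then
\[
\Big|\int c\,\varphi_x\,|D|\varphi\,dx\Big|
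\le\tfrac12\norm{\tilde c_x}_\infty\norm{|D|^{1/2}\varphi}_2^2 .
\]
\end{lemma}

\begin{proof}
Let $\varphi^+$ be the positive-frequency part of $\varphi$. Then
$\varphi_x|D|\varphi=-2\im(D\varphi^+)^2$. Since $(D\varphi^+)^2$ has
positive spectrum,
\[
\int c\,(D\varphi^+)^2dx=\int\overline{\tilde c}\,(D\varphi^+)^2dx
=\int_0^\infty\!\!\int\overline{D\tilde c}\,(De^{-yD}\varphi^+)^2\,dx\,dy.
\]
Now use $\int_0^\infty\norm{De^{-yD}\varphi^+}_2^2\,dy
=\frac14\norm{|D|^{1/2}\varphi}_2^2$.
\end{proof}

We shall use the weights
\[
\phi_-(x)=\int_x^\infty\jb y^{-5}dy\sim\jb{x_+}^{-4},\qquad
\phi_+(x)=2+\arctan x,
\]
where $x_+=\max(x,0)$.

\begin{lemma}\label{kato}
For real $f\in H^\infty$,
\[
-2\int\phi_\pm f\,\px|D|f\,dx
=\pm2\big\||D|^{1/2}(|\phi_\pm'|^{1/2}f)\big\|_2^2
+O\Big(\int\phi_\pm f^2dx\Big).
\]
\end{lemma}

\begin{proof}
Write $\phi=\phi_\pm$, $F=\phi^{1/2}f$ and $\omega=\eta\omega+\omega_1$.
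The kernel of $(\eta\omega)(D)$ is $O(\jb x^{-3})$. We claim that
$\phi^{1/2}(\eta\omega)(D)\phi^{-1/2}$ is bounded on $L^2$. This is clear
for $\phi_+$. For $\phi_-$ its kernel is $O(\jb{x-y}^{-3})$ when
$\jb{y_+}\le4\jb{x_+}$, and $O((|x|+|y|)^{-1})$ otherwise. Young's and
Hilbert's inequalities prove the claim.

The symbol $\omega_1$ is smooth and of order two, and $\phi'/\phi$ is
bounded with all its derivatives. The symbolic calculus gives
\[
\phi^{1/2}i\omega_1(D)\phi^{-1/2}
=i\omega_1(D)-\frac{\phi'}{2\phi}\,\omega_1'(D)+O_{L^2\to L^2}(1).
\]
Pair this operator applied to $F$ with $-2F$. The first term is
skew-adjoint. In the second, $\omega_1'-2|\xi|$ is bounded, and so is the
commutator of $|D|$ with $(|\phi'|/\phi)^{1/2}$.
\end{proof}

\begin{lemma}\label{decay}
Let $W(t)=e^{-t\px|D|}$ and $|t|\le1$. Then
\[
\norm{\jb x^2W(t)f}_{H^7}\les\norm{\jb x^2f}_{H^9},\qquad
\norm{\jb x^4\px W(t)f}_\infty\les\norm{\jb x^4f}_{H^6}.
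\]
\end{lemma}

\begin{proof}
The first two derivatives of $e^{-it\omega(\xi)}$ are $O(\jb\xi^2)$. The
first four derivatives of $\xi e^{-it\omega(\xi)}$ are $O(\jb\xi^5)$, apart
from a bounded multiple of the Dirac mass at $0$ in the fourth. Use
Plancherel's theorem for the first estimate and Fourier inversion for the
second.
\end{proof}

If $u$ solves \eqref{mBO}, $v$ is smooth and $w=u-v$, then
\begin{equation}\label{weq}
\pt w+\px|D|w=\px\big(v^2w+vw^2+\tfrac13w^3\big)-\cP(v).
\end{equation}
With $\cL=\pt+\px|D|-v^2\px$, integration by parts gives
\begin{align}
\frac d{dt}\norm w_2^2&=\int(v^2)_xw^2+\tfrac23v_xw^3-2\cP(v)w\,dx,
\label{L2}\\
\frac d{dt}\int w\varphi\,dx&=\int w\,\cL\varphi
-\varphi_x\big(vw^2+\tfrac13w^3\big)-\cP(v)\varphi\,dx.\label{dual}
\end{align}

\section{Approximate Solutions}

We construct five packets which collide at $t=0$ and leave behind a
prescribed low-frequency state $b_*+2\re(e^{i\beta}Z_x)$. Call $(b_*,Z)$
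\emph{admissible} if $b_*$ is real, both functions have spectrum in
$|\xi|\le2N_-^2$, and
\begin{equation}\label{adm}
\norm{b_*}_2\le R,\qquad\norm{\jb xb_*}_2\le N_-^2,\qquad
\norm{\jb xZ}_2\le N_-^2N^{-9/2}.
\end{equation}
All estimates below are uniform over admissible pairs.

Let $b$ solve \eqref{mBO} with $b(\tau')=b_*$. Since $N_-^C|I|\ll1$, the
classical energy estimates and the identity $[\px|D|,x]=2|D|$ show that $b$
exists on $I$, with
\begin{equation}\label{b}
\norm{\px^ib}_2\les N_-^{2i},\qquad\norm{\jb x\px^ib}_2\les N_-^{2i+2},
\qquad\norm{b-b_*}_{H^1}\les a^{-1}.
\end{equation}
In particular $b=\cO(1)$. Define the real phases
\[
\Phi_j(t,x)=\xi_j\int_{-\tau}^tb^2\big(t',x-2\xi_j(t-t')\big)\,dt',\qquad
\Phi(x)=\frac12\int_{-\infty}^xb_*^2 .
\]
Use the spatial argument of $b$ as the variable of integration. Then
\eqref{b} shows that multiplication by $e^{\pm i\Phi_j}$ preserves each
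class $\cO(\mu)$, and that $\Phi_j=\Phi+O(a^{-1/2})$ in the collision
region.

Let $c_0$ be the constant in \eqref{c0} below, which depends only on $\nu$.
Put
\[
\mathcal VF=F+c_0\,b_*\int_{-\infty}^xb_*F.
\]
This operator is bounded on $L^2$. The equation $\mathcal VF=Z$ is solved
by $F=Z-c_0b_*Y$, where $Y'+c_0b_*^2Y=b_*Z$ and $Y(-\infty)=0$. Hence
\begin{equation}\label{F}
\norm{\jb x\px^iF}_2\les N_-^{C(i+1)}N^{-9/2}.
\end{equation}
Choose the profiles
\begin{gather*}
\chi(y)=\eta\Big(\frac y{200\lambda}\Big),\qquad
f_1(y)=f_4(y)=f_5(y)=\eta\Big(\frac y{100\lambda}\Big),\qquad
f_3(y)=\frac{\lambda\eta(\lambda y)}{\int\eta},\\
f_2\big((1-\nu_2/\nu_3)x\big)
=\frac{\nu_1^{3/2}\nu_3}{2(1+i)}\,N^{9/2}e^{-i\Phi(x)}\eta(x/\lambda)F(x).
\end{gather*}
Below, $f_j$ is evaluated at $x-2\xi_jt$ and $\chi$ at $x-2\xi_1t$. Let
\[
\kappa=a\xi_1^{-1/2},\qquad\sigma=a^{3/2}/N,\qquad
\rho(t)=a^{-7/8}e^{a^2t},\qquad
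\mu_p=\kappa^{|p_1|}h^{|p|-|p_1|}\rho^{|p_0|}.
\]
On $I$ we have $\rho\le1$, and so $\mu_p\mu_{p'}\le\mu_{p+p'}$. The leading
amplitudes are
\begin{equation}\label{lead}
\begin{gathered}
A^0_0=b,\qquad A^0_{e_j}=hf_je^{i\Phi_j}\quad(2\le j\le5),\qquad
A^0_{e_1}=\kappa\chi e^{i\Phi_1+ia^2\chi^2t},\\
A^0_{e_1\pm e_0}=(1+i)\,a^{-1/8}\rho\,\kappa f_1e^{i\Phi_1+ia^2\chi^2t}.
\end{gathered}
\end{equation}
We put $A^0_{-p}=\overline{A^0_p}$ and let all other $A_p^0$ vanish. Thus
$A_p^0=\cO(\lambda^C\mu_p)$. For a sum $v=\sum A_pe^{i\Theta_p}$ we write
$(v^3)_p=\sum_{p'+p''+p'''=p}A_{p'}A_{p''}A_{p'''}$.

\begin{proposition}\label{wkb}
There is a finite sum $v=v^\beta=\sum A_pe^{i\Theta_p}$ on $I$, with
amplitudes $A_p=A_p^0+X_p=\overline{A_{-p}}$ independent of $\beta$, such
that:

(a) $A_p$ is supported in $\cT_j$ whenever $p_j\ne0$, $A_p=0$ for
exceptional $p$, and $A_0(\tau')=b_*$.

(b) $X_p=\cO(a^{-1/5}\mu_p)$ for primary $p$, and $X_p=\cO(\sigma\mu_p)$
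for secondary $p$.

(c) For non-exceptional $p$, the expressions $E_p$ in \eqref{Ep} below are
$\cO(N_+^{-7})$. Moreover $\norm{\cP(v)-r}_{L^\infty_tL^2_x}\le N_+^{-6}$,
where
\[
r=-\frac13\sum_{p\text{ exceptional}}\px\big[(v^3)_pe^{i\Theta_p}\big]
\]
is supported in the collision region.
\end{proposition}

\begin{proof}
For non-exceptional $p\ne0$ we have $|\xi_p|\ge a\gg\lambda$. On the
corresponding term we may replace $|D|$ by $\sgn(\xi_p)D$, with an $L^2$
error smaller than every power of $1/N$. Then $\cP(v)$ becomes
$\sum E_pe^{i\Theta_p}$, where
\begin{equation}\label{Ep}
\begin{aligned}
E_p&=\big(i\Omega_p+\pt+2|\xi_p|\px-i\sgn(\xi_p)\px^2\big)A_p
-\tfrac13(i\xi_p+\px)(v^3)_p\quad(p\ne0),\\
E_0&=(\pt+\px|D|)A_0-\tfrac13\px(v^3)_0 .
\end{aligned}
\end{equation}
Consider finite families $X$ satisfying (a). Say that $X$ has \emph{size
$d$} if $X_p=\cO(d\mu_p)$ for primary $p$ and $X_p=\cO(d\sigma\mu_p)$ for
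secondary $p$. We shall write the non-exceptional equations $E_p=0$ in the
form $X=\mathcal M(X)$ and prove the following statement.
\begin{quote}
$(*)$ If $X,X'$ have size $a^{-1/5}$, then $\mathcal M(X)$ has size
$\lambda^Ca^{-1/4}$. If also $X-X'$ has size $d$, then
$\mathcal M(X)-\mathcal M(X')$ has size $\lambda^Ca^{-1/8}d$.
\end{quote}
Expand $A_0=b+X_0$. Every monomial of $(v^3)_p$ is $\cO(\lambda^C\mu_p)$.
It is $\cO(\lambda^C\sigma\mu_p)$ if it has a \emph{secondary factor}, that
is, a factor $X_{p'}$ with $p'$ secondary. Differences are estimated by
replacing one factor at a time.

\emph{Case 1: $p\ne0$ is secondary.} Define $\mathcal M(X)_p$ by solving
$E_p=0$ for the term $i\Omega_pA_p$. By \eqref{gap}, the linear terms and
the monomials with a secondary factor contribute
$\cO(\lambda^Ca^{-1}\sigma\mu_p)$. If $|\Omega_p|\gtrsim N^2$, the other
monomials contribute $\cO(\lambda^CN^{-1}\mu_p)$. If not, such a monomial
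has $|p|\le3$, so $p=le_0$ or $p=\pm e_j+le_0$ with $l\ne0$, $j\ge2$. It
then contains two factors whose $e_1$ indices cancel. This gives an extra
factor $\kappa^2$ and the contribution $\cO(\lambda^CaN^{-1}\mu_p)$. In all
cases we gain $\lambda^Ca^{-1/2}$ relative to $\sigma\mu_p$.

\emph{Case 2: $p=0$.} Integrate
\[
\pt X_0=-\px|D|X_0+\tfrac13\px\big[(v^3)_0-b^3\big]
\]
backwards from $X_0(\tau')=0$. Each monomial on the right has a secondary
factor or two primary factors. So the right side is
$\cO(\lambda^C(\sigma+\kappa^2))$. Since $|I|\les a^{-2}\log N$, we gain at
least $\lambda^Ca^{-1/2}$ relative to $\sigma$.

\emph{Case 3: $p=e_j$, $j\ge2$.} The operator
$\pt+2\xi_j\px-i\xi_jb^2$ annihilates $A_p^0$. Keep it on the left side of
the equation, and solve for $X_p$ along characteristics with
$X_p(-\tau)=0$. The terms on the right are $\cO(\lambda^Ca^{3/2}\mu_p)$,
except for $2i\xi_jA_p\sum_l|A_{e_1+le_0}|^2$. That term is
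$\cO(\lambda^Ca^2\mu_p)$ and is supported in the collision region, of
duration $O(\lambda/N)$. Integration therefore gains $\lambda^Ca^{-1/2}$.

\emph{Case 4: $p=e_1+le_0$.} Write
$A_p=\kappa e^{i\Phi_1+ia^2\chi^2t}(\chi\mathbf 1_{l=0}+q_l)$. Since
$\xi_1\kappa^2=a^2$ and $\Omega_p=l^2a^2$, the equations become
\begin{equation}\label{MI}
(\pt+2\xi_1\px)q_l+ia^2l^2q_l-ia^2\chi^2(q_l+\bar q_{-l})=a^2Q_l+G_l.
\end{equation}
Here $Q_l$ consists of quadratic and cubic terms in $q$, with coefficients
that are polynomials in $\chi$. The remainder is
$G_l=\cO(\lambda^Ca^{3/2}\rho^{|l|})$. Indeed, it comes from $2la\px$ and
$\px^2$, from $(ila+\px)(v^3)_p$, from monomials with a secondary factor,
and from $\xi_1|A_{e_j}|^2A_p$ with $j\ge2$. The leading terms
$q^0_{\pm1}=(1+i)a^{-1/8}\rho f_1$ solve the homogeneous system, because
$\chi=1$ on the support of $f_1$. We solve for $q-q^0$ with zero value at
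$-\tau$.

Along a characteristic, the propagator for $(q_l,\bar q_{-l})$ from $t'$ to
$t\ge t'$ has norm at most $e^{a^2(t-t')}$, since $\chi^2\le1$. For $l=0$
the generator is nilpotent, and the norm is $O(\log N)$. For $l\ne0$ the
function $e^{-a^2t}\rho^{|l|}$ is nondecreasing. Thus a source
$\cO(d\rho^{|l|})$ produces a solution $\cO(a^{-2}d\rho^{|l|})$. The bounds
on $x$ derivatives follow by differentiating \eqref{MI}, each use of
Duhamel's formula costing a power of $\log N$. The bounds on $t$
derivatives follow from the equation. Since
$q_l=\cO(\lambda^Ca^{-1/8}\rho^{|l|})$, the term $Q_l$ contributes size
$\lambda^Ca^{-1/4}$, and its differences gain $\lambda^Ca^{-1/8}$. The term
$G_l$ gains $\lambda^Ca^{-1/2}$.

The remaining primary indices are treated by conjugation. Products and the
four solution operators preserve (a), so $(*)$ is proved. Start from $X=0$
and iterate $\mathcal M$. Consecutive differences gain at least $a^{-1/9}$
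at each step. After a number of steps depending only on $\eps$ we obtain
(b) and (c). Finally, an exceptional index involves at least two different
tubes, which gives the support of $r$.
\end{proof}

\begin{lemma}\label{props}
The function $v$ has the following properties.

(a) On $I$ we have $|\px^iv|\les N^{i+2}\jb x^{-1}$,
$\norm{v_x}_\infty\lea N^{1/2}$ and $\norm{v-b_*}_{H^s}\les a^{-1}$.

(b) Let $\mathsf c=(A^0_{e_1})^2e^{2i\theta_1}$. Then
$\norm{\mathsf c_x}_\infty\le2a^2+1$ and
$\norm{\px(v^2-\mathsf c-\bar{\mathsf c})}_{L^1_IL^\infty_x}\le1$.

(c) $v(\tau')=b_*+z_x+O_{L^2}(N^{-10})$, where
\begin{equation}\label{z}
\operatorname{supp}z\subset[N^{19/20},\infty),\qquad
\norm z_1\les N^{-0.98},\qquad\norm{z_x}_2\les N^{-0.49}.
\end{equation}

(d) If $u$ satisfies \eqref{ap} and $\norm{u-v}_{L^\infty_tL^2_x}\le d\le
N^{-2}$ on a subinterval of $I$, then
$\norm{u-v}_{L^4_tL^\infty_x}\les d^{2/7}$ there.
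\end{lemma}

\begin{proof}
Part (a) follows from \eqref{b} and Proposition \ref{wkb}. For its last
bound, note that the terms with $p\ne0$ are $\lea N^{s-1/2}$ in $H^s$.

In (b) the first bound follows from \eqref{lead}. For the second, the
derivative of $b$ times a primary term is at most
$\lambda^CN\kappa\jb{Nt}^{-1}$, by the decay of $b$ and the location of the
tubes. Its time integral is $\lea N^{-1/2}$. All other terms have
derivative at most $\lambda^Ca^{2-1/5}$, and $|I|\les a^{-2}\log N$.

For (c), every tube lies in $x\ge N^{19/20}$ at time $\tau'$. Take
\[
z=\sum_{p\ne0}\sum_{j=0}^J(-1)^j(i\xi_p)^{-j-1}\px^jA_p\,e^{i\Theta_p}
\]
with $J$ large in terms of $\eps$. Then $\norm z_1\lea N^{-1}$ and
$\norm{z_x}_2\lea N^{-1/2}$.

For (d), split at the frequency $K=d^{-10/7}$. Bernstein's inequality,
\eqref{ap} and (a) give the bound $K^{1/2}d+K^{-1/5}+N/K\les d^{2/7}$.
\end{proof}

\section{The Five-Wave Collision}

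By a \emph{remainder at frequency $N$} we mean a function $z_x+e$, where
$z$ satisfies \eqref{z} and
\begin{equation}\label{e}
\norm e_2\les N^{-5/2},\qquad\norm e_{H^{-10}}\les N^{-9/2}\lambda^{-1/2}.
\end{equation}

\begin{proposition}\label{collision}
Let $u$ be a smooth solution satisfying \eqref{ap} on $J=[-h,\tau']$. If
$\norm{(u-v^\beta)(-h)}_2\le N^{-10}$, then
$u(\tau')-b_*-2\re(e^{i\beta}Z_x)$ is a remainder at frequency $N$.
\end{proposition}

We first compute the resonant terms. Let $\Pi=\prod_{j=1}^5A_{\pi_j}$.

\begin{lemma}\label{coef}
Let $\Gamma=4/\nu_1$. There are constants $\Gamma_j$, depending only on
$\nu$, such that pointwise
\begin{align*}
\big|\tfrac13(v^3)_\psi-\Gamma N^{-1}\Pi\big|&\lea N^{-9/2},\\
\big|\tfrac13(v^3)_{\psi-\pi_j}A_{\pi_j}-\Gamma_jN^{-1}b\,\Pi\big|
&\lea N^{-9/2},
\end{align*}
and $|(v^3)_{\psi-\pi_1+le_0}|\lea N^{-4}$ for $l\ne0$. Moreover
$\widetilde F=\Gamma N^{-1}\int\Pi\,dt$ satisfies
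\begin{equation}\label{FF}
\norm{\widetilde F-F}_2\les N_-^C\lambda^{-1}N^{-9/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $p$ be one of the indices in the statement. As $|p|\ge4$, each monomial
of $(v^3)_p$ has a secondary factor. If it has two, or if some of the
indices $e_1,\dots,e_5$ cancel in it, it is $\lea N^{-2}h^{|p|}$ and can be
discarded. Exceptional amplitudes vanish. In the remaining monomials, the
secondary factor $A_{p'}$ therefore has $|p'|=2$ or $3$, and
$|\Omega_{p'}|\gtrsim N^2$. Let $V$ be the sum of $b$ and the primary terms
of $v$. The equation for $A_{p'}$ gives
\[
\Big|A_{p'}-\frac{\xi_{p'}}{3\Omega_{p'}}(V^3)_{p'}\Big|
\lea N^{-2}h^{|p'|}.
\]
For $p=\psi-\pi_j$ the result is a constant multiple of
$N^{-1}b\prod_{i\ne j}A_{\pi_i}$. For $p=\psi-\pi_1+le_0$ with $l\ne0$
nothing is left, since there is no factor to supply the index $e_0$.

For $p=\psi$ we are left with
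$2\sum_{i<j}A_{\pi_i}A_{\pi_j}A_{\psi-\pi_i-\pi_j}$. With
$\zeta_j=\mathbf s_j\nu_j$ this gives the coefficient
\[
\Gamma=2\sum_{i<j}
\frac{2(\zeta_i+\zeta_j)}
{\omega(\zeta_i+\zeta_j)-\omega(\zeta_i)-\omega(\zeta_j)}.
\]
The fraction equals $\nu_i^{-1}+\nu_j^{-1}$ if the signs agree, and
$-1/\min(\nu_i,\nu_j)$ if they differ. Since
$\nu_1>\nu_4,\nu_5>\nu_2,\nu_3$, the sum of the fractions is
\[
\Big(\frac2{\nu_1}+\frac2{\nu_2}+\frac2{\nu_3}+\frac1{\nu_4}
+\frac1{\nu_5}\Big)
-\Big(\frac2{\nu_2}+\frac2{\nu_3}+\frac1{\nu_4}+\frac1{\nu_5}\Big)
=\frac2{\nu_1}.
\]

Finally, $f_1=f_4=f_5=1$ on the support of $f_2f_3$. By \eqref{lead} and
Proposition \ref{wkb}(b), in the collision region
\[
\Pi=h^5\big[(1+i)\nu_1^{-1/2}e^{i\Phi}f_2f_3+O(a^{-1/20})\big].
\]
Also
\[
\int f_2f_3\,dt=\frac1{2N\nu_3}\int
f_2\Big(\Big(1-\frac{\nu_2}{\nu_3}\Big)x+\frac{\nu_2}{\nu_3}y\Big)f_3(y)\,dy.
\]
The function $f_3$ is a mollifier of width $1/\lambda$. The choice of $f_2$
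and \eqref{F} now give \eqref{FF}.
\end{proof}

The constant used in Section 4 is
\begin{equation}\label{c0}
c_0=-\frac i\Gamma\sum_{j=1}^5\mathbf s_j\Gamma_j .
\end{equation}

\begin{proof}[Proof of Proposition \ref{collision}]
Let $w=u-v$. Since $(v^3)_p=\cO(\lambda^C\sigma\mu_p)$ for exceptional $p$,
we have $\norm r_{L^1_tL^2_x}\lea N^{-3}$. As long as
$\norm w_2\le N^{-5/2}$, Lemma \ref{props} gives
\[
\int_J\norm{(v^2)_x}_\infty+\norm{v_x}_\infty\norm w_\infty\,dt
\les1+a^2\tau'+a^CN^{1/2-5/7}\les1 .
\]
By \eqref{L2} and continuity,
\begin{equation}\label{w3}
\norm w_{L^\infty_JL^2_x}\lea N^{-3}.
\end{equation}

To find $w(\tau')$ more precisely we construct an approximate solution of
$\cL\varphi=0$. Let $\varphi_*\in H^\infty$ be real with
$\norm{\varphi_*}_{H^{10}}\le1$, and solve
\[
(\pt+\px|D|-A_0^2\px)\varphi_0=0,\qquad\varphi_0(\tau')=\varphi_* .
\]
Since $\lambda^C|J|\ll1$, energy estimates give
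$\norm{\varphi_0}_{H^{10}}\les1$ and $\norm{\pt\varphi_0}_{H^8}\lea1$. Let
$U_j$ be the sum of the primary terms of $v$ with $p_j\ne0$, for
$1\le j\le5$. Set
\[
g=-2\int_x^\infty A_0\px\varphi_0,\qquad
\varphi=\varphi_0+g\sum_{j=1}^5\frac{U_j}{2\xi_j}.
\]
Then $|\px^ig|\les\lambda^{i+C}$ for $i\le9$, and $|g_t|\lea1$. Up to errors
$O(N^{-3})$ in $L^2$, caused by replacing $|D|$ with $\pm D$ and by the
residuals $E_p$, we have
\begin{align*}
\Big|\cL\varphi_0+2A_0\px\varphi_0\sum_jU_j\Big|
&\lea N^{-1}\mathbf 1_\cT|\px\varphi_0|,\\
|\cL(gU_j)-g\cL U_j-2\xi_jg_xU_j|&\lea h\mathbf 1_\cT,\\
|\cL U_j|&\lea(h+|b|)\mathbf 1_\cT.
\end{align*}
The last line uses the primary equations, which give
$|(\pt+\px|D|-b^2\px)U_j|\lea h$, and the bound
$|v^2-b^2|\lea h|b|+N^{-1}$. The displayed main terms cancel, because
$g_x=2A_0\px\varphi_0$. A fixed point $x$ spends time $O(\lambda/N)$ in
$\cT$, so
\[
\norm{\mathbf 1_\cT f}_{L^1_JL^2_x}
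\les(\tau'\lambda/N)^{1/2}\norm f_{L^2_xL^\infty_J}.
\]
We apply this to $f=b$ and $f=\px\varphi_0$, whose time derivatives are
$\lea1$ in $L^2$. It follows that
$\norm{\cL\varphi}_{L^1_JL^2_x}\lea N^{-3/2-1/40}$.

Integrate \eqref{dual} over $J$ and use \eqref{w3}. The nonlinear terms are
$\lea N^{-6}$, as $|\varphi_x|\lea1$. At time $\tau'$ we have
$|g|\lea N^{-19/20}$ on $\cT$, by \eqref{adm}. Therefore
\begin{equation}\label{pair}
\Big|\int w(\tau')\varphi_*\,dx+\iint r\varphi\,dx\,dt\Big|
\lea N^{-9/2-1/40}.
\end{equation}

Consider first $-\iint r\varphi_0$. The terms with $p\notin\Z\psi$ have
frequency $\sim N$ and are negligible. So are those with $|p|\ge6$. By
Lemma \ref{coef}, the indices $\pm\psi$ give
$2\re(e^{i\beta}\int\varphi_*\px\widetilde F)$. Here and below we replace
$\varphi_0,b,g$ by their values at $\tau'$, and $e^{ia^2t}$ by $1$. The
resulting error is $\lea N^{-9/2}\tau'$.

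The rest of $-\iint r\varphi$ is a sum over an exceptional index $p$ and a
primary index $p'$. Each term is at most
$\lambda^C\sigma\kappa^5/N\les\lambda^Ca^{13/2}N^{-9/2}$. If
$p+p'\notin\Z\psi$, nine integrations by parts in $x$ gain $(\lambda/a)^9$.
If $|p|\ge6$, we gain $\kappa^2$. By Lemma \ref{coef}, the only terms left
are $(p,p')=\pm(\psi-\pi_j,\pi_j)$, with the derivative in $r$ falling on
the phase. Since $\xi_{\psi-\pi_j}=-\mathbf s_jN\nu_j$, they give twice the
real part of
\[
e^{i\beta}\frac{c_0}2\int g(\tau')\,b_*\widetilde F\,dx
=e^{i\beta}c_0\int\varphi_*\,
\px\Big(b_*\int_{-\infty}^xb_*\widetilde F\Big)dx .
\]
Altogether
\[
\int w(\tau')\varphi_*\,dx
=2\re\Big(e^{i\beta}\int\varphi_*\,\px\mathcal V\widetilde F\,dx\Big)
+O(a^{-1}N^{-9/2}).
\]
By \eqref{FF} and $\mathcal VF=Z$, the function
$w(\tau')-2\re(e^{i\beta}Z_x)$ satisfies the second bound in \eqref{e}. It
satisfies the first by \eqref{w3} and \eqref{adm}. Lemma \ref{props}(c)
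completes the proof.
\end{proof}

\section{A Stability Estimate}

We now show that a remainder at the next frequency $N_+$ does not disturb
the amplification at frequency $N$. The parameter $\lambda$ of that
remainder is $\lambda_+=N_+^{\eps^2}=N^{1/\eps}$. Thus $N^C\ll\lambda_+$
for every absolute constant $C$ that occurs.

\begin{lemma}\label{adjoint}
Let $t_1\in I$, and let $\cL\varphi=0$, where $\varphi(t_1)$ is a real
Schwartz function with $\norm{\jb x^4\varphi(t_1)}_{H^{10}}\le1$. For
$-\tau\le t\le t_1$,
\[
\norm{\varphi(t)}_{H^{10}}+\norm{\jb x^4\varphi_x(t)}_\infty
\les N^Ce^{a^2(t_1-t)} .
\]
\end{lemma}

\begin{proof}
We have $\frac d{dt}\norm{|D|^{1/2}\varphi}_2^2=2\int
v^2\varphi_x|D|\varphi$. Apply Lemma \ref{hankel} with $c=v^2$. To obtain
$\tilde c$, subtract from $c$ the negative-frequency part of
$\bar{\mathsf c}$. The positive-frequency part of $\bar{\mathsf c}$ is
$O(N^{-10})$ in $W^{1,\infty}$. Lemma \ref{props}(b) therefore gives
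\begin{equation}\label{sharp}
\norm{|D|^{1/2}\varphi(t)}_2\les e^{a^2(t_1-t)}.
\end{equation}

Let $f=\px^{10}\varphi$ and $G=\jb x^{-1}\varphi_x$. Differentiate the
equation, integrate its highest-order term by parts, and use Lemmas
\ref{kato} and \ref{props}(a). This gives
\[
-\frac d{dt}\int\phi_+f^2+\norm{\jb x^{-1}f}_{H^{1/2}}^2
\les\int\phi_+f^2+N^C\norm G_{H^9}^2 .
\]
Now $\norm G_{H^{19/2}}\les\norm{\jb x^{-1}f}_{H^{1/2}}+\norm G_{H^9}$ and
$\norm G_{H^{-1/2}}\les\norm{|D|^{1/2}\varphi}_2$. By interpolation, the
last term above can be absorbed on the left at the cost of
$N^C\norm{|D|^{1/2}\varphi}_2^2$. Hence \eqref{sharp} gives the required
bound for $\norm f_2$.

The $L^2$ norm of $\varphi$ is then controlled by
\[
\varphi(t)=W(t-t_1)\varphi(t_1)-\int_t^{t_1}W(t-t')(v^2\varphi_x)(t')\,dt'.
\]
Use this formula twice more, with Lemma \ref{decay} and
$|\px^i(v^2)|\les N^{i+4}\jb x^{-2}$. In turn we bound
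$\jb x^2v^2\varphi_x$ in $H^9$, $\jb x^2\varphi$ in $H^7$,
$\jb x^4v^2\varphi_x$ in $H^6$, and $\jb x^4\varphi_x$ in $L^\infty$. Each
step costs at most $N^C$.
\end{proof}

\begin{proposition}\label{stab}
Let $-\tau\le t_0\le-h$, and let $u$ be a smooth solution satisfying
\eqref{ap} on $[t_0,-h]$. If $(u-v^\beta)(t_0)$ is a remainder at frequency
$N_+$, then $\norm{u-v^\beta}_2\le N^{-10}$ on $[t_0,-h]$.
\end{proposition}

\begin{proof}
Write $w=u-v$ and $w(t_0)=z_x+e$. On $[t_0,-h]$ we have $r=0$, so
$\norm{\cP(v)}_2\le N_+^{-6}$. We argue by continuity, on an interval where
$\norm w_2\le\lambda_+^{-1/4}$. There Lemma \ref{props}(d) gives
\begin{equation}\label{small}
N^C\norm w_{L^4_tL^\infty_x}\le1 .
\end{equation}
Define
\[
E(t)=\int\phi_-w^2dx,\qquad
Y(t)=\sup_{t_0\le t'\le t}e^{-a^2(t'-t_0)}\norm{\jb x^{-4}w(t')}_{H^{-10}}.
\]
By \eqref{z} and \eqref{e} at frequency $N_+$,
\begin{equation}\label{init}
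E(t_0)+\norm{\jb x^{-4}z}_1\les N_+^{-3.8-0.98}+N_+^{-5}\les N_+^{-4.7}.
\end{equation}

The cubic terms in \eqref{weq} contribute to $E'$ the quantity
\[
\int\phi_-\big((v^2)_xw^2+\tfrac23v_xw^3\big)
-\phi_-'\big(v^2w^2+\tfrac43vw^3+\tfrac12w^4\big)\,dx .
\]
Since $|\phi_-'|\les\phi_-$, Lemmas \ref{kato} and \ref{props}(a) give
\[
E'+\norm{\jb x^{-5/2}w}_{H^{1/2}}^2
\les\big(1+N^C\norm w_\infty+\norm w_\infty^2\big)E
+N^C\!\int\jb x^{-2}\phi_-w^2+N_+^{-12}.
\]
Splitting at $|x|=N^C$, we bound the integral term by
$E+N^C\norm{\jb x^{-4}w}_2^2$. Interpolate this norm between $H^{1/2}$ and
$H^{-10}$, and absorb the $H^{1/2}$ part on the left. Gronwall's
inequality, \eqref{small} and \eqref{init} yield
\begin{equation}\label{E}
E(t)\les N_+^{-4.7}+N^Ce^{2a^2(t-t_0)}Y(t)^2 .
\end{equation}

Next integrate \eqref{dual}, with $\varphi$ as in Lemma \ref{adjoint}. The
initial term is $\int e\varphi-z\varphi_x$, which is controlled by
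\eqref{e} and \eqref{init}. Since $\jb x^{-4}\les\phi_-$, the nonlinear
terms are at most
\[
N^C\norm{\jb x^4\varphi_x}_\infty(1+\norm w_\infty)E.
\]
Recall that $e^{a^2(t-t_0)}\le e^{a^2\tau}=N_+^{9/2}$. Taking the supremum
over $\varphi$ and using \eqref{E}, we obtain
\[
Y\les N^C\big(N_+^{-9/2}\lambda_+^{-1/2}+N_+^{9/2}Y^2\big).
\]
At $t_0$ the quadratic term is absent. As $N^C\lambda_+^{-1/2}\ll1$,
continuity gives $Y\les N^CN_+^{-9/2}\lambda_+^{-1/2}$. Hence
$E\les N^C\lambda_+^{-1}$.

Finally, $\int|(v^2)_x|w^2\les\norm w_2^2+N^CE$, again by splitting at
$|x|=N^C$. So \eqref{L2} and \eqref{small} give
\[
\norm w_2\les N_+^{-0.49}+N^C\lambda_+^{-1/2}\ll\lambda_+^{-1/4}\le N^{-10}.
\]
This closes the continuity argument.
\end{proof}

\section{Proof of Theorem \ref{main}}

Denote the exponent in the theorem by $s_0$, and fix
$s\in(\max(s_0,0.49),1/2)$. Let $f$ be real with
$\widehat f\in C_c^\infty$. Such functions are dense in $H^{s_0}$, so it
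suffices to find $u_0$ arbitrarily close to $f$ in $H^s$. Put
$R=\norm f_{H^s}+1$, and take $T$ from Lemma \ref{apriori}.

Choose $N_1$ large and let $N_{k+1}=N_k^{\eps^{-3}}$. A subscript $k$ on a
parameter from \eqref{param} means that $N=N_k$. At level $k$ we translate
time by $\tau_k$. Then $I$ becomes $[0,t_k]$ and the time $-h$ becomes
$T_k$, where
\[
t_k=\tau_k+\tau_k',\qquad T_k=\tau_k-h_k .
\]
For large $N_1$ we have $t_1\le T$, $t_{k+1}<T_k$ and
$a_k^2t_{k+1}\le\log2$.

\emph{Step 1. The approximate solutions.} Start with the admissible pair
$(b_*^1,Z^1)=(f,0)$. Given $(b_*^k,Z^k)$, let $v_k^\beta$ be the function
from Proposition \ref{wkb}. Expand it in $\beta$ at time $t_{k+1}$:
\[
v_k^\beta(t_{k+1})=\sum_lS_le^{il\beta}.
\]
At this time $\rho\le2N_{k+1}^{-9/2}$. So the terms with $|l|\ge2$ are
$O(N_{k+1}^{-8})$ in $L^2$, and $\norm{\jb xS_1}_2\les N_kN_{k+1}^{-9/2}$.
The tubes are disjoint at this time. Hence the phases in $S_1$ have indices
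$e_0+p_1e_1$, and $a_k\le|\xi_p|\les N_k$. Define
\[
b_*^{k+1}=P_{\le N_k^2}S_0,\qquad
Z^{k+1}=\px^{-1}(P_{\le N_k^2}-P_{\le1})S_1 .
\]
The parts removed by these projections are smaller than every fixed power
of $1/N_k$. Thus
\begin{equation}\label{match}
v_k^\beta(t_{k+1})=b_*^{k+1}+2\re(e^{i\beta}Z_x^{k+1})
+O_{L^2}(N_{k+1}^{-5}).
\end{equation}
Averaging Lemma \ref{props}(a) in $\beta$ gives
\begin{equation}\label{cauchy}
\norm{b_*^{k+1}-b_*^k}_{H^s}
+\sup_{\beta,\,t}\norm{v_k^\beta(t)-b_*^k}_{H^s}\les N_k^{-\eps}.
\end{equation}
Also $\norm{\jb xb_*^{k+1}}_2\les N_k$ and
$\norm{\jb xZ^{k+1}}_2\les N_kN_{k+1}^{-9/2}$. So the new pair is
admissible at frequency $N_{k+1}$. A level depends on the preceding one
only through admissibility. All constants are therefore uniform in $k$, and
one choice of $N_1$ works for every level.

By \eqref{cauchy}, $b_*^k$ converges in $H^s$ to some $u_0$ with
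$\norm{u_0-f}_{H^s}\les N_1^{-\eps}$. For every $\beta$, the functions
$v_k^\beta(0)$ converge to this same $u_0$ and have $H^s$ norm at most $R$.

\emph{Step 2. The exact solutions.} Let $u_n^\beta$ be the smooth solution
on $[0,T]$ with datum $v_n^\beta(0)$. It satisfies \eqref{ap} uniformly in
$n$ and $\beta$. We claim that
\begin{equation}\label{track}
\norm{u_n^\beta(T_k)-v_k^\beta(T_k)}_2\le N_k^{-10},\qquad1\le k\le n .
\end{equation}
For $k=n$ this is Proposition \ref{stab} with zero remainder. Suppose it
holds at level $k+1$. By Proposition \ref{collision} and \eqref{match},
$(u_n^\beta-v_k^\beta)(t_{k+1})$ is a remainder at frequency $N_{k+1}$.
Proposition \ref{stab} then gives \eqref{track} at level $k$.

\emph{Step 3. Passage to the limit.} Fix $\beta$. The sequence $u_n^\beta$
is bounded in $L^\infty_tH^s$, and its time derivatives are bounded in
$L^\infty_tH^{-2}$. A subsequence converges in $C([0,T];L^3_{loc})$ to a
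distributional solution $u=u^\beta$. This solution satisfies \eqref{ap}, is
weakly continuous in $H^s$, and has $u(0)=u_0$.

Mass is conserved, by the commutator argument of \cite{CET}. Indeed, with
$\tilde u=P_{\le K}u$,
\[
\frac d{dt}\norm{\tilde u}_2^2
=-\frac23\int\tilde u_x\big(P_{\le K}(u^3)-\tilde u^3\big)dx.
\]
In the convolution defining $P_{\le K}(u^3)$, expand $u(x-y)^3$ about
$\tilde u(x)$. The linear term has mean zero, so
$\norm{P_{\le K}(u^3)-\tilde u^3}_1\les\norm u_\infty K^{-2s}$. By
\eqref{ap}, $\norm{\tilde u_x}_{L^4_tL^\infty_x}\les K^{4/5}$. The change
in $\norm{\tilde u}_2^2$ is thus $O(K^{4/5-2s})$, which tends to zero.

It follows that $u\in C([0,T];L^2)$. If $t_n'\to t$, then along the
subsequence $u_n^\beta(t_n')$ converges weakly to $u(t)$, and the $L^2$
norms converge as well. So the convergence holds in $C([0,T];L^2)$, and by
interpolation in $C([0,T];H^{s_0})$. This proves (a) and (b).

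\emph{Step 4. Separation.} At time $T_k$ the only terms of $v_k^\beta$ that
depend on $\beta$ have indices $p_0e_0+p_1e_1$. Their spatial frequencies
are separated by at least $a_k$, so they are orthogonal up to negligible
errors. By \eqref{lead} and Proposition \ref{wkb}(b),
$\norm{A_{\pi_1}(T_k)}_2\gtrsim N_k^{-1/2}$. Letting $n\to\infty$ in
\eqref{track}, we find $c>0$ such that
\[
\norm{u^\beta(T_k)-u^{\beta'}(T_k)}_2
\ge c\,|e^{i\beta}-e^{i\beta'}|N_k^{-1/2}-3N_k^{-10}.
\]
This proves (c). \qed

\begin{proof}[Proof of Corollary \ref{cor}]
The open set contains a datum $u_0$ from Theorem \ref{main}. By (b), a
continuous extension would force all the $u^\beta$ to agree for small
positive times. This contradicts (c).
\end{proof}

\section{Limit Behavior}

\begin{proof}[Proof of Theorem \ref{limit}]
We have $0\le1+|y|-y\coth y\le1$. Hence the symbol of
$(\mathcal G_\delta-\mathcal H)\px^2$ is bounded by $|\xi|/(2\pi\delta)$.
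Let $U$ be an $H^\infty$ solution of \eqref{mBO} on $[0,T]$, and let
$U_\delta$ be the classical solution of \eqref{mFDF} with the same datum.
As long as $\norm{U_\delta-U}_{H^2}\le1$, the energy estimate gives
\[
\frac d{dt}\norm{U_\delta-U}_{H^2}
\le C(U)\big(\norm{U_\delta-U}_{H^2}+\delta^{-1}\big).
\]
So for large $\delta$ the solution $U_\delta$ exists on $[0,T]$, and it
tends to $U$ in $C([0,T];H^2)$. Apply this to the $n$th smooth
approximation $U$ of $u^\beta$ given by Theorem \ref{main}(b). Choose
$\delta_n\ge n$ so that the distance is at most $1/n$, and take
$u_n=U_{\delta_n}$.
\end{proof}

\end{document}
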